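\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\GHto}{\xrightarrow{\>\mathrm{GH}\>}}
\newcommand{\IFto}{\xrightarrow{\;\;\mathrm{F}\;\;}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\sm}{\smallsetminus}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\set}{set}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
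\DeclareMathOperator{\vol}{Vol}

\begin{document}

\title[Limits of manifolds with vanishing mass]{The intrinsic flat limits of asymptotically flat manifolds with vanishing mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the intrinsic flat limits of asymptotically flat manifolds with nonnegative scalar curvature, no closed interior minimal hypersurfaces, and ADM mass tending to zero. Nothing is excised. Assuming uniform control of the ends and a weak volume bound, we prove that every limit is obtained from Euclidean space by decreasing distances. In dimensions $n\ge4$, every compactly supported way of decreasing distances occurs. In dimension three, the ones that occur are exactly those with connected fibers and a geodesic quotient.

It follows that, in this setting, the convergence to a Euclidean ball conjectured by Lee and Sormani holds if and only if distances between boundary points approach their Euclidean values. We also show that in dimension three our volume bound is sharp, and that volumes can fail to approach the Euclidean value even when the regions converge to a Euclidean ball in the Gromov-Hausdorff sense.
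\end{abstract}

\maketitle

\section{Introduction}

By the positive mass theorem, Euclidean space is the only complete asymptotically flat manifold with nonnegative scalar curvature and zero ADM mass. The \emph{stability} problem asks what becomes of a sequence of such manifolds whose masses tend to zero. Almost anything can be hidden behind a horizon, so one keeps only the part outside of all closed minimal hypersurfaces. Thin wells still prevent Gromov-Hausdorff convergence. Lee and Sormani~\cite[Conjecture 6.2]{LS} conjectured that these exterior regions converge to Euclidean space in the intrinsic flat sense of Sormani and Wenger~\cite{SW}, and they proved this in spherical symmetry. For graphical hypersurfaces it was established in work of Huang, Lee, and Sormani~\cite{HLS}, Allen and Perales~\cite{AP}, and Huang, Lee, and Perales~\cite{HLP}. The last of these papers is our starting point. Sormani's recent survey restates the conjecture together with convergence of volumes~\cite[Conjecture 1.5]{Sor}.

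Two things are known in general. Dong and Song~\cite{DS} proved in dimension three that after a set with small boundary area is excised, the rest of the manifold, \emph{with its own length metric}, is close to Euclidean space. Wang and Zhang~\cite{WZ} recently extended this to all dimensions. These theorems do not control the excised set or the paths that run through it. In the other direction, Kazaras and Xu~\cite[Corollary 1.8]{KX} disproved the Lee-Sormani conjecture by inserting a ``drawstring'' along a circle: their limit is $\E^3$ with the circle pulled to a point. Related ways of shortening distances appear in~\cite{BS, LNN, LT}. This leaves open the question behind the conjecture. What \emph{are} the limits, and are drawstrings the only obstruction?

In this paper we answer this question for sequences with uniformly controlled ends, provided that the enclosed volumes are $o(m^{-1/(n-2)})$, where $m$ is the mass. We show that every limit is the push-forward of a Euclidean region under the quotient map of a pseudometric $d(x,y)\le|x-y|$. In dimension three, this map must have connected fibers and the quotient must be a geodesic space (Theorem~\ref{thm:main}). There are no other restrictions (Theorem~\ref{thm:converse}). In dimension three, then, every limit can be produced by drawstrings, and a wormhole cannot form without a horizon. In higher dimensions it can. As a consequence we obtain a necessary and sufficient condition for the conclusion of the Lee-Sormani conjecture (Corollary~\ref{cor:criterion}). Finally, we find a second failure of the conjecture, which involves no shortcuts: a well of tiny diameter can hold a large volume (Theorem~\ref{thm:volume}). The same example shows that our volume hypothesis is sharp in dimension three.

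The results of Section~\ref{sec:general} make no assumption on scalar curvature. The main one says that, in the absence of horizons, a region with small boundary area is invisible to the flat norm even if its volume is large. In Section~\ref{sec:application} we state and prove the main theorems. The proof of Theorem~\ref{thm:main} uses the preprint~\cite{WZ} when $n\ge4$, and the proof of Theorem~\ref{thm:converse} uses the drawstrings of~\cite{KX} when $n=3$.

\section{Contractions of Euclidean space as intrinsic flat limits}\label{sec:general}

We use the integral currents of Ambrosio and Kirchheim~\cite{AK} and the integral current spaces of~\cite{SW}.

\begin{notation}
Throughout, $n\ge3$, $g_\E$ is the Euclidean metric, and $B(r)\subset\E^n$ is the closed ball of radius $r$ about the origin. We write $|E|$ for the volume of $E$ in the appropriate dimension, $\cur{E}$ for its current, and $\M$ for the mass of a current. The flat norm $\F(T)$ is the infimum of $\M(R)+\M(V)$ over integral currents with $T=R+\partial V$. A region in a Riemannian manifold carries the \emph{restriction} of the ambient distance. Positive constants $c$ and $C$ may change from line to line but do not depend on the index $j$ of a sequence.
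\end{notation}

We first describe the spaces that will appear as limits.

\begin{defn}\label{def:contraction}
A \emph{contraction} of $\E^n$ is a pseudometric $d(x,y)\le|x-y|$ such that, for some compact set $K$,
\begin{equation}\label{eq:support}
d(x,y)=\min\Big\{|x-y|,\ \min_{a,b\in K}\big(|x-a|+d(a,b)+|b-y|\big)\Big\}
\end{equation}
for all $x,y$. We say that $d$ is \emph{supported in} $K$. Let $\pi:\E^n\to\E^n/d$ be the projection to the associated metric space. It is proper, because $d(x,y)\ge|x-y|-\diam K$. We call $d$ \emph{monotone} if $\E^n/d$ is a geodesic space and every fiber of $\pi$ is connected.

For any compact set $K\subset\E^n$ of finite perimeter, we define the (possibly zero) integral current space
\[ K_d:=\big(\set(\pi_\#\cur{K}),\,d,\,\pi_\#\cur{K}\big).\]
\end{defn}

Pulling a compact connected set to a point gives a monotone contraction. So does a Riemannian metric $g\le g_\E$ that equals $g_\E$ outside a compact set. Identifying two distinct points gives a contraction that is not monotone.

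\begin{defn}\label{def:exterior}
An \emph{exterior manifold} is a smooth, complete, connected, oriented Riemannian manifold $(M^n,g)$ with the following properties. It has one end, which is asymptotically flat in the sense that $g-g_\E\in C^{2,\alpha}_{-\tau}$ in some coordinates, with $\tau>\frac{n-2}2$. Its boundary is compact and minimal, or empty. Its interior contains no closed embedded minimal hypersurface. When $n\ge8$, we also count as minimal hypersurfaces the stationary integral varifolds whose singular set has dimension at most $n-8$.

We say that $M$ is \emph{$(r_0,\Lambda)$-controlled} if the complement of a bounded open neighborhood of $\partial M$ is identified with $\{|x|\ge r_0\}\subset\R^n$ in such a way that
\[ \Lambda^{-1}g_\E\le g\le\Lambda g_\E\quad\text{and}\quad|\partial g|\le\Lambda.\]
For $r\ge r_0$ we then set $\Omega(r):=M\sm\{|x|>r\}$ and $\Sigma(r):=\{|x|=r\}$.
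\end{defn}

For a bounded set $E$ of finite perimeter in an exterior manifold, let
\[ P(E):=\M(\partial\cur{M\sm E}).\]
This is the perimeter of the union of $E$ with a collar attached behind $\partial M$. In particular $P(E\cap F)+P(E\cup F)\le P(E)+P(F)$. We call $E$ \emph{outward-minimizing} if $P(E)\le P(F)$ for all bounded $F\supset E$.

We will use the following form of Gromov's isoperimetric inequality~\cite{Gro}.

\begin{thm}[Wenger~\cite{Wen}]\label{thm:wenger}
Every $k$-dimensional integral cycle $S$ in $\ell^\infty$, with $k\ge1$, bounds an integral current of mass at most $C(k)\M(S)^{(k+1)/k}$.
\end{thm}

Our first result turns the absence of minimal hypersurfaces into a flat norm estimate.

\begin{thm}\label{thm:thin}
Let $M$ be an exterior manifold, embedded in $\ell^\infty$ by a distance preserving map. If $E\subset M$ is outward-minimizing and $P(E)\le A$, where $0<A\le1$, then
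\[ \F(\cur{E})\le C(n)A^{\frac1{n-1}}\big(|E|+A\big).\]
\end{thm}

\begin{proof}
Let $v=A^{n/(n-1)}$ and $E_0=E$. Given an outward-minimizing set $E_i$, let $E_{i+1}$ minimize $P$ among the sets $F\subset E_i$ with $|E_i\sm F|\le v$. Then $P(E_{i+1})\le P(E_i)$. Moreover $E_{i+1}$ is outward-minimizing, since for bounded $F\supset E_{i+1}$,
\[ P(F)\ge P(F\cap E_i)+P(F\cup E_i)-P(E_i)\ge P(F\cap E_i)\ge P(E_{i+1}).\]

We claim that if $|E_i\sm E_{i+1}|<v$, then $E_{i+1}$ is null. Indeed, if $F$ differs from $E_{i+1}$ only in a sufficiently small ball, then $F\cap E_{i+1}$ is a competitor, and
\[ P(F)\ge P(F\cap E_{i+1})\ge P(E_{i+1}).\]
Thus $\partial\cur{M\sm E_{i+1}}$ locally minimizes area in $M$. Since $\partial M$ is minimal, the strong maximum principle~\cite{Whi} shows that this current consists of some components of $\partial M$ and a part with compact support in the interior. By regularity theory the latter is a closed minimal hypersurface, so it is empty. Since $M$ is connected and $E_{i+1}$ is bounded, the claim follows.

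Hence $E_I$ is null for some $I\le|E|/v+1$. By Theorem~\ref{thm:wenger}, $\partial\cur{M\sm E_i}=\partial R_i$ with $\M(R_i)\le Cv$. The current $\cur{E_i\sm E_{i+1}}+R_i-R_{i+1}$ is then a cycle of mass at most $Cv$, so it equals $\partial V_i$ with $\M(V_i)\le Cv^{(n+1)/n}$. Summing over $i$ gives $\cur{E}=R_I-R_0+\partial\sum V_i$. Therefore $\F(\cur E)\le Cv+C(|E|+v)v^{1/n}$, which is the desired estimate.
\end{proof}

The excision theorems of~\cite{DS,WZ} produce the following kind of object.

\begin{defn}
An \emph{$(\eps,A)$-chart} on an exterior manifold $M$ consists of an open set $G\subset M\sm\partial M$ with bounded complement and a smooth, proper, orientation preserving embedding $u:\overline G\to\E^n$ such that $Y:=u(G)$ has bounded complement,
\[ |u^*g_\E-g|_g\le\eps,\quad\text{and}\quad\cH^{n-1}(\partial G)\le A.\]
Here $\partial G=\overline G\sm G$.
\end{defn}

The next theorem says that charts determine the limit of the \emph{whole} region $\Omega_j(r)$, with its true distance function.

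\begin{thm}\label{thm:limit}
Let $(M_j,g_j)$ be $(r_0,\Lambda)$-controlled exterior manifolds with distance functions $d_j$ and $(\eps_j,A_j)$-charts $u_j:G_j\to Y_j$, where $A_j>0$. Assume that
\[ \eps_j\to0\quad\text{and}\quad A_j^{\frac1{n-1}}\big(1+|\Omega_j(r_0)|\big)\to0.\]
After passing to a subsequence and translating the $u_j$, the following statements hold.
\begin{enumerate}[(i)]
\item There are a contraction $d$ and sets $Y_j^*\subset Y_j$ with $|\E^n\sm Y_j^*|\to0$ such that $\psi_j:=u_j^{-1}:Y_j^*\to(M_j,d_j)$ is $(1+o(1))$-Lipschitz, and $d_j(\psi_j(y),\psi_j(y'))-d(y,y')\to0$ uniformly for bounded $y,y'\in Y_j^*$.
\item On $\cE:=\{|x|>r_0\}$, the metrics $g_j$ converge locally uniformly to a metric $g_\infty$. There is a locally isometric embedding $\iota:(\cE,g_\infty)\to\E^n$ with $d_j(x,x')\to d(\iota(x),\iota(x'))$, and $K(r):=\E^n\sm\iota(\{|x|>r\})$ is compact for $r>r_0$.
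\item For every $r>r_0$, we have $\Omega_j(r)\IFto K(r)_d$.
\end{enumerate}
\end{thm}

\begin{proof}
The isoperimetric inequalities in $\E^n$ and in the exterior of a ball give
\begin{equation}\label{eq:smallvolume}
|\E^n\sm Y_j|+|\cE\sm G_j|\le CA_j^{\frac n{n-1}}.
\end{equation}
Remove from $G_j$ each point $p$ for which
\[ \int_{\partial Y_j}|u_j(p)-z|^{1-n}\,d\cH^{n-1}(z)>\sqrt{A_j},\]
and each point $p\in\cE$ for which, in the coordinates of $\cE$,
\[ \int_{\partial G_j\cap\cE}|p-z|^{1-n}\,d\cH^{n-1}(z)>\sqrt{A_j}.\]
Call the remaining set $G_j^*$, and let $Y_j^*=u_j(G_j^*)$. By the weak type estimate for Riesz potentials, $|G_j\sm G_j^*|\to0$.

If $y\in Y_j^*$, the rays from $y$ that meet $\partial Y_j$ fill a solid angle of at most $\sqrt{A_j}$. So for $y,y'\in Y_j^*$, some point within distance $CA_j^{1/2n}|y-y'|$ of their midpoint is joined to both by segments in $Y_j$. This proves that $\psi_j$ is $(1+o(1))$-Lipschitz. The Arzel\`a-Ascoli argument now gives a limit pseudometric $d(y,y')\le|y-y'|$. We check~\eqref{eq:support} below.

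We prove (ii): The bounds on $g_j$ give a subsequential limit $g_\infty$. Let $p,q\in G_j^*$ lie in a fixed coordinate ball whose closure is contained in $\cE$. The same visibility argument shows that $|u_j(p)-u_j(q)|$ is at most the $g_\infty$-length of the segment $pq$ plus $o(1)$. So after translating and passing to a subsequence, there is a map $\iota:\cE\to\E^n$ which does not increase $g_\infty$-length, such that $u_j(p_j)\to\iota(x)$ whenever $p_j\in G_j^*$ and $p_j\to x$. Consequently
\[ |\iota(x)-\iota(x')|\ge d(\iota(x),\iota(x'))=\lim_{j\to\infty}d_j(x,x')\ge c\min\{|x-x'|,\ |x|+|x'|-2r_0\}.\]
For nearby points the limit is the $g_\infty$-distance. So $\iota$ is an injective local isometry, and it is proper on $\{|x|\ge r\}$. By invariance of domain, $\iota(\{|x|>r\})$ is an unbounded open set with compact boundary $\iota(\Sigma(r))$. Hence $K:=K(r)$ is compact and has finite perimeter. The Lipschitz bound on $\psi_j$ also gives the following fact:
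\begin{equation}\label{eq:back}
\text{if $y_j\in Y_j^*$ and $y_j\to\iota(x)$, then $\psi_j(y_j)\to x$.}
\end{equation}

To see that $d$ is supported in $K$, consider a shortest path from $\psi_j(y_j)$ to $\psi_j(y_j')$, where $y_j\to y$ and $y_j'\to y'$. If it misses $\Omega_j(r)$, its length is at least $|y-y'|-o(1)$. Otherwise, cut it at its first and last points in $\Omega_j(r)$. Each of these lies on $\Sigma(r)$ or is an endpoint of the path, and so by~\eqref{eq:back} they give rise to limit points $a,b\in K$. The length is then at least $|y-a|+d(a,b)+|b-y'|-o(1)$ along a subsequence. This proves~\eqref{eq:support}, and hence (i).

We prove (iii): Let $K_j=u_j(G_j\cap\Omega_j(r))$. We claim that $|K_j\triangle K|\to0$. By~\eqref{eq:back}, a compact subset of $\E^n\sm K$ eventually misses $K_j\cap Y_j^*$. Next, suppose that $y_j\in Y_j^*\sm K_j$ converges to $y$. Then $\psi_j(y_j)$ stays in a bounded part of $\{|x|\ge r\}$, so $y\in\iota(\{|x|\ge r\})$. Thus a compact subset of $K\sm\iota(\Sigma(r))$ eventually misses $Y_j^*\sm K_j$. This proves the claim locally. Now choose $r_j\in(r,r+1)$ with $|\Sigma(r_j)\sm G_j^*|\to0$. Outside a fixed large ball, the perimeter of the bounded set $u_j(G_j\cap\Omega_j(r_j))$ tends to zero, and therefore so does its volume. The claim follows.

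Fix a ball $B\supset K$. By (i), we can glue $M_j$ to $\pi(B)$ and embed the result in $\ell^\infty$, preserving distances on both pieces, so that $\|\psi_j-\pi\|\to0$ uniformly on $B\cap Y_j^*$. Extend $\psi_j$ from $B\cap Y_j^*$ to a $2$-Lipschitz map $\Psi_j:B\to\ell^\infty$. Then $\|\Psi_j-\pi\|\to0$ uniformly on $B$, and the straight line homotopy gives
\[ \F\big(\Psi_{j\#}\cur K-\pi_\#\cur K\big)\le C\big(|K|+|\partial K|\big)\sup_B\|\Psi_j-\pi\|\to0.\]
The currents $\Psi_{j\#}\cur K$ and $\cur{G_j\cap\Omega_j(r)}$ both differ from $\psi_{j\#}\cur{K\cap K_j\cap Y_j^*}$ by mass $o(1)$.

It remains to deal with $Z_j:=M_j\sm G_j$. Let $E_j$ minimize $P$ among bounded sets containing $Z_j$. It exists because the end is foliated by mean-convex spheres near infinity. Then $E_j$ is outward-minimizing and $P(E_j)\le A_j$. The set $u_j(E_j\sm Z_j)$ has perimeter at most $CA_j$, so $|E_j\sm Z_j|\to0$. By~\eqref{eq:smallvolume}, $|Z_j\sm\Omega_j(r_0)|\to0$. So Theorem~\ref{thm:thin} gives
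\[ \F\big(\cur{Z_j\cap\Omega_j(r)}\big)\le CA_j^{\frac1{n-1}}\big(|\Omega_j(r_0)|+1\big)+o(1)\to0.\]
Altogether $\F(\cur{\Omega_j(r)}-\pi_\#\cur K)\to0$, which proves (iii).
\end{proof}

For a family $\cA$ of compact subsets of a ball, let $d_\cA$ be the largest pseudometric below the Euclidean distance in which each member of $\cA$ has diameter zero. The next lemma explains the relation between monotone contractions and drawstrings.

\begin{lem}\label{lem:curves}
Let $d$ be a monotone contraction. There is a ball $B$ such that $d$ is a uniform limit of pseudometrics $d_\cA$, where each $\cA$ is a finite family of disjoint smooth simple closed curves in the interior of $B$.
\end{lem}

\begin{proof}
Let $d$ be supported in $K$, and choose $B$ so that its interior contains the compact set $\{z: d(z,K)\le\diam K\}$. We first work with arbitrary families of continua in this compact set.

\underline{Claim:} Suppose that $d':=d_{\cA'}\ge d-a$, and let $x,y\in K$ and $\delta>0$. Then we can add continua to $\cA'$ so that the resulting pseudometric $d''$ satisfies $d''(x,y)\le d(x,y)$ and $d''\ge d-3a-\delta$.

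Let $\gamma$ be a unit speed shortest path from $\pi(x)$ to $\pi(y)$, and choose $0=t_0\le t_1\le\dots\le t_I=d(x,y)$ with $I\ge1$ and steps at most $\delta$. Let $C_0=\{x\}$ and $C_i=\pi^{-1}(\gamma([t_{i-1},t_i]))$. These are continua, since $\pi$ is proper and has connected fibers. Define
\[ h_i(z)=\min_{0\le k\le i}\big(t_k+d'(C_k,z)\big),\qquad D_i=C_i\cap\{h_{i-1}\ge t_i\},\]
and add to $\cA'$ all components of $D_1,\dots,D_I$.

We show by induction that $d''(x,\cdot)\le h_i$. This is clear for $i=0$. The continuum $C_i$ meets $C_{i-1}$, on which $h_{i-1}\le t_i$. Recall that each component of a proper closed subset of a continuum meets the relative boundary of that subset. It follows that each component of $D_i$ contains a point where $h_{i-1}=t_i$. By the inductive hypothesis, $d''(x,\cdot)\le t_i$ on all of $C_i$, and so $d''(x,\cdot)\le h_i$. In particular $d''(x,y)\le t_I=d(x,y)$.

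The function $h_I$ is $1$-Lipschitz for $d'$ and equals $t_i$ on $D_i$, so it is $1$-Lipschitz for $d''$. On $\bigcup C_i$ it satisfies $-a\le h_I-d(x,\cdot)\le\delta$. For $w,w'\in\bigcup C_i$ we have $d(w,w')=|d(x,w)-d(x,w')|$, and hence $d''(w,w')\ge d(w,w')-a-\delta$. Cutting an arbitrary chain at its first and last points in $\bigcup C_i$ proves the Claim.

Starting from the empty family, apply the Claim successively to all pairs in a finite $\eps$-net of $K$, with $\delta$ sufficiently small. By~\eqref{eq:support}, the resulting family satisfies $|d_\cA-d|\le4\eps$ everywhere. By Dini's theorem, $d_\cA$ is uniformly approximated using finite subfamilies. Finally, if each of $k$ sets is moved by Hausdorff distance $\delta$, the pseudometric changes by at most $2k\delta$. Since $n\ge3$, any $k$ continua can be approximated in Hausdorff distance by disjoint smooth simple closed curves.
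\end{proof}

Our last general result says that a stable surface with a nondegenerate main part cannot have thin tentacles. It is the source of the difference between dimension three and higher dimensions. Testing stability with functions of distance goes back to Pogorelov~\cite{Pog}. See~\cite{CM, Rei, Xu} for related estimates.

\begin{prop}\label{prop:tentacle}
Let $S_j$ be closed connected Riemannian surfaces with Gauss curvature $\kappa$ and $|S_j|\to a\in(0,\infty)$. Assume that there are constants $\lambda,C>0$ and $\eps_j\to0$ such that, for all Lipschitz functions $\phi$ and all sets $D\subset S_j$ of finite perimeter,
\begin{gather}
\int_{S_j}|\nabla\phi|^2+(\kappa+\lambda^2)\phi^2\ge0,\label{eq:spectral}\\
\min\{|D|,|S_j\sm D|\}\le C|\partial D|^2+\eps_j.\label{eq:isop}
\end{gather}
Then the areas of the balls of any fixed radius in $S_j$ have a positive lower bound independent of $j$.
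\end{prop}

\begin{proof}
Let $O\subset S_j$ be a smooth domain such that $O$ and its complement are connected. Let $\rho$ be the signed distance from $\partial O$, positive in $O$, and assume $\min\rho\le-\delta<0$. We first show that
\begin{equation}\label{eq:growth}
|\{0\le\rho\le R\}|\le C(\lambda,\delta,R)\,|\{|\rho|\le2\delta\}|.
\end{equation}
We may assume $2\delta<R\le\max\rho$, since the constant obtained below is uniform for bounded $R$. Let $L(t)$ be the length of $\{\rho=t\}$. For almost every $t\in(0,R)$, each component of $\{0\le\rho\le t\}$ has a boundary curve in $\partial O$ and, since $O$ is connected, another in $\{\rho=t\}$. So its Euler characteristic is nonpositive. The Fiala-Hartman inequality for parallel curves (see~\cite{Har} and~\cite[Chapter 4]{SST}) bounds the distributional derivative $L'$ above by the total geodesic curvature of $\{\rho=t\}$, corners included. With Gauss-Bonnet, this gives
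\[ L'(t)\le k_0-\int_{\{0\le\rho\le t\}}\kappa,\]
where $k_0$ is the total geodesic curvature of $\partial O$. The same holds on the other side of $\partial O$ up to distance $\delta$, with $-k_0$ in place of $k_0$.

Choose a smooth function $\phi$ on $[-\delta,R]$ that is nondecreasing on $[-\delta,0]$ and nonincreasing on $[0,R]$, with $\phi(-\delta)=0$, $\phi=1$ near $0$, and $\phi(t)=c\sinh(\lambda(R-t))$ on $[\delta,R]$. Extend it by zero. Multiply the two inequalities by $|(\phi^2)'|$, integrate by parts, and add. The terms with $k_0$ cancel, and we obtain $\int\kappa\,\phi(\rho)^2\le-\int_{-\delta}^R(\phi^2)''L\,dt$. So by~\eqref{eq:spectral},
\[ 0\le\int_{-\delta}^R\big(\phi'^2+\lambda^2\phi^2-(\phi^2)''\big)L\,dt.\]
On $[\delta,R]$ the factor in parentheses equals $-\phi'^2-\lambda^2\phi^2\le-c^2\lambda^2$. This proves~\eqref{eq:growth}.

Now suppose, to get a contradiction, that $|B(q_j,5\delta)|\to0$ along a subsequence. Let $r_j$ be the distance from $q_j$, and let $a_j$ be a median of $r_j$. By~\eqref{eq:isop} and the co-area formula, the function $V(t)=|\{r_j>a_j+t\}|$ satisfies $V\le CV'^2+\eps_j$ for almost every $t>0$, and so does $|\{r_j<a_j-t\}|$. Integrating, we find $R_0$ independent of $j$ such that
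\[ |\{|r_j-a_j|>R_0\}|\to0.\]
Thus $|B(q_j,s_j)|\to0$ for $s_j=\max\{5\delta,a_j-R_0\}$. By the co-area formula applied to a smoothing of $r_j$, there are smooth connected domains $D_j$ with
\[ B(q_j,s_j-4\delta)\subset D_j\subset B(q_j,s_j-2\delta)\quad\text{and}\quad|\partial D_j|\to0.\]
By~\eqref{eq:isop}, every union of components of $S_j\sm D_j$ has area close to $0$ or to $a$. So one component $O_j$ has area tending to $a$. Its complement is connected. Its signed distance function satisfies $\rho(q_j)\le-\delta$ and $\{|\rho|\le2\delta\}\subset B(q_j,s_j)$, and on $O_j$ we have $\rho\le r_j-s_j+4\delta$. Hence for $R=2R_0+4\delta$, the left side of~\eqref{eq:growth} tends to $a$ while the right side tends to zero.
\end{proof}

\section{Application to the positive mass theorem}\label{sec:application}

\begin{defn}
Let $\cM_n(r_0,\Lambda)$ be the class of $n$-dimensional $(r_0,\Lambda)$-controlled exterior manifolds whose scalar curvature is nonnegative and integrable. We write $m$ for the ADM mass, which is nonnegative by the positive mass theorem. (See~\cite{BW} for general $n$.)
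\end{defn}

We assume nothing about symmetry, topology, or depth, and the rate of decay at infinity need not be uniform. The following two theorems classify the limits.

\begin{thm}\label{thm:main}
Let $n\ge3$, and let $M_j\in\cM_n(r_0,\Lambda)$ satisfy
\begin{equation}\label{eq:hyp}
m_j\to0\quad\text{and}\quad m_j^{\frac1{n-2}}\vol(\Omega_j(r_0))\to0.
\end{equation}
After passing to a subsequence, the metrics on $\{|x|>r_0\}$ converge to a metric that admits a locally isometric embedding into $\E^n$, and there is a contraction $d$ of $\E^n$ such that
\[ \Omega_j(r)\IFto K(r)_d\quad\text{for all }r>r_0,\]
where $K(r)$ is the compact region bounded by the image of $\Sigma(r)$. If $n=3$, then $d$ is monotone.
\end{thm}

\begin{thm}\label{thm:converse}
Let $d$ be a contraction of $\E^n$, and if $n=3$, assume that it is monotone. Then there are $r_0$ and manifolds $M_j\in\cM_n(r_0,2)$, diffeomorphic to $\R^n$ and Schwarzschild on $\{|x|\ge r_0\}$, such that $m_j\to0$ and, for all $r>r_0$,
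\[ \vol(\Omega_j(r))\to\vol(B(r))\quad\text{and}\quad\Omega_j(r)\IFto B(r)_d.\]
\end{thm}

The following consequence of Theorem~\ref{thm:main} is a corrected form of the Lee-Sormani conjecture.

\begin{cor}\label{cor:criterion}
Let $M_j\in\cM_n(r_0,\Lambda)$ satisfy~\eqref{eq:hyp}, assume that $g_j\to g_\E$ locally uniformly on $\{|x|>r_0\}$, and let $r>r_0$. Then $\Omega_j(r)\IFto B(r)$ if and only if
\begin{equation}\label{eq:boundary}
\liminf_{j\to\infty}d_j(x,y)\ge|x-y|\quad\text{for all }x,y\in\Sigma(r).
\end{equation}
\end{cor}

Condition~\eqref{eq:boundary} is automatic when the coordinates extend to a $1$-Lipschitz map $M_j\to\E^n$. In particular it holds for graphs of any codimension, without the hypotheses on level sets and depth used in~\cite{HLS,HLP}.

In those papers the volumes converge as well. One might expect this to be a general consequence of a diameter bound, in which case the second condition in~\eqref{eq:hyp} would be redundant for bounded diameter. This is false.

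\begin{thm}\label{thm:volume}
Let $v>0$. There are two sequences $M_j\in\cM_3(1,2)$, diffeomorphic to $\R^3$ and Schwarzschild on $\{|x|\ge1\}$, with $m_j\to0$ and $\Omega_j(r)\GHto B(r)$ for all $r>1$, that have the following respective properties.
\begin{enumerate}[(i)]
\item $\Omega_j(r)\IFto B(r)$, but $\vol(\Omega_j(r))\to\vol(B(r))+v$.
\item $m_j\vol(\Omega_j(r))\to v$, and no subsequence of $\Omega_j(r)$ converges in the intrinsic flat sense to any integral current space.
\end{enumerate}
\end{thm}

\subsection{Proof of convergence in Theorem~\ref{thm:main}}\label{sec:convergence}

In this subsection, scalar curvature enters only through the next lemma. It is due to Dong and Song~\cite{DS} for $n=3$ and to Wang and Zhang~\cite{WZ} in general. We explain how to obtain the form that we need.

\begin{lem}\label{lem:chart}
Let $M\in\cM_n(r_0,\Lambda)$, let $\mu>m$, and let $\eps>0$ be smaller than a dimensional constant. Then $M$ has a $(C\eps,A)$-chart with $A=C(\mu/\eps^2)^{\frac{n-1}{n-2}}$, where $C=C(n)$.

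If $n=3$, the chart can be taken to be the restriction of a proper harmonic map $u:M\to\E^3$. Moreover, the function $Q:=\big|(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}-\mathrm{Id}\big|$ tends to zero at infinity, is at least $1$ on $\partial M$, and satisfies
\begin{equation}\label{eq:Q}
\int_{\{Q\le1/2\}}|\nabla Q|^2\le Cm.
\end{equation}
\end{lem}

\begin{proof}
Let $n\ge4$. Theorem~1.2 of~\cite{WZ} applies to a complete oriented manifold without boundary, with finitely many asymptotically flat ends and nonnegative integrable scalar curvature, whose distinguished end has harmonic asymptotics and mass $m'>0$. It provides a closed region $E$ containing that end, with smooth compact boundary of area at most $C(m'/\eps^2)^{\frac{n-1}{n-2}}$, and an orientation preserving diffeomorphism of $E$ onto a closed Euclidean region with bounded complement, with metric distortion at most $C\eps$.

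If $\partial M\neq\emptyset$, double $M$, smooth the metric along $\partial M$, and restore nonnegative scalar curvature by a conformal change, as in~\cite{Bray,Miao}. Make the mass positive by a further small conformal change, and make the ends harmonically flat by the density theorem~\cite{SY}. These steps change the mass, and the metric in $C^0$, by arbitrarily small amounts. So we may apply the theorem just quoted with $0<m'<\mu$. If $\partial M=\emptyset$, let $G$ be the interior of $E$. Otherwise let $\sigma$ be the reflection of the double, and let $G$ be the interior of $(E\cap M)\sm\sigma(E)$. Since $E$ has only one end, $M\sm G$ is bounded. Also $\partial G\subset\partial E\cup\sigma(\partial E)$, so $G$ is as required.

Now let $n=3$. Let $u^1,u^2,u^3$ be the harmonic functions asymptotic to positively oriented asymptotically flat coordinates, with Neumann condition on $\partial M$. Bray, Kazaras, Khuri, and Stern~\cite{BKKS} proved that $\int_M|\nabla^2u^a|^2/|\nabla u^a|\le16\pi m$, which implies~\eqref{eq:Q}. On $\partial M$ the three gradients are linearly dependent, so $Q\ge1$ there.

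We follow~\cite{DS}. For $t\le2\eps$, let $G_t$ be the unbounded component of $\{Q<t\}$, and let $a(t)=|\partial G_t|$. On $G_t$ the map $u$ is an orientation preserving local diffeomorphism. For regular values $s<t$, the Sobolev inequality applied to the integer valued multiplicity function of $u|_{G_t\sm G_s}$ gives $|G_t\sm G_s|\le C(a(s)+a(t))^{3/2}$. By the co-area formula and~\eqref{eq:Q}, the function $I(\rho)=\int_{3\eps/2-\rho}^{3\eps/2+\rho}a(t)\,dt$ therefore satisfies $I\le C\mu^{1/2}(I')^{3/4}$. Integrating over $[\eps/4,\eps/2]$ yields $I(\eps/4)\le C\mu^2\eps^{-3}$. So $a(t)\le C\mu^2\eps^{-4}$ for some regular value $t$.

Cover $u(\partial G_t)$ by finitely many open balls of total boundary area at most $C\mu^2\eps^{-4}$, and let $Y$ be the unbounded component of the complement of their closures. Over the unbounded component of $\E^3\sm u(\partial G_t)$, the map $u|_{G_t}$ is a covering, and it has one sheet near infinity. So we may take $G=G_t\cap u^{-1}(Y)$.
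\end{proof}

Assume~\eqref{eq:hyp}. We can choose $\mu_j>m_j$ and $\eps_j\to0$ such that
\[ (\mu_j/\eps_j^2)^{\frac1{n-2}}\big(1+|\Omega_j(r_0)|\big)\to0.\]
The charts given by Lemma~\ref{lem:chart} then satisfy the hypotheses of Theorem~\ref{thm:limit}. This proves all of Theorem~\ref{thm:main} except for its last sentence.

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
Every subsequence has a further subsequence as in Theorem~\ref{thm:limit}. Here $\iota$ is the restriction of a Euclidean isometry, so $K=K(r)$ is a ball of radius~$r$.

If~\eqref{eq:boundary} holds, then $d$ is Euclidean on $\partial K$. Any two points $y,y'\in K$ lie, in this order, on a chord with endpoints $a,b\in\partial K$, and
\[ |a-b|=d(a,b)\le|a-y|+d(y,y')+|y'-b|.\]
So $d$ is Euclidean on $K$, and every subsequential limit is $B(r)$.

Conversely, suppose that $K_d$ is isometric to $K$. Choosing a $\pi$-preimage in $K$ of each point of $K_d$ gives a map $K\to K$ that does not decrease distances. Such a self-map of a compact metric space is a surjective isometry. So $d$ is Euclidean on $K$, and~\eqref{eq:boundary} follows from Theorem~\ref{thm:limit}(ii).
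\end{proof}

\subsection{Proof of monotonicity in Theorem~\ref{thm:main}}\label{sec:monotone}

Let $n=3$. We keep the harmonic maps $u_j$ of Lemma~\ref{lem:chart} and the notation of Theorem~\ref{thm:limit}.

\begin{prop}\label{prop:connected}
Let $C_j\subset M_j$ be connected sets, and let $f_j=d_j(\cdot,C_j)$. Suppose that $f_j\circ\psi_j$ converges locally uniformly to a function $f$ on $\E^3$ whose zero set $F$ is compact. Then $F$ is connected.
\end{prop}

This implies that $d$ is monotone. Indeed, given $y,y'\in\E^3$, let $C_j$ be a shortest path from $\psi_j(y_j)$ to $\psi_j(y_j')$, where $y_j\to y$ and $y'_j\to y'$. A $1$-Lipschitz limit $f$ exists along a subsequence, and
\[ \{y,y'\}\subset F\subset\{z: d(y,z)+d(z,y')=d(y,y')\}.\]
If $d(y,y')=0$, then $F$ joins $y$ to $y'$ within their fiber. In general, the connected set $F$ contains a $d$-midpoint of $y$ and $y'$. A proper metric space with midpoints is geodesic.

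To prove the proposition, we will take a surface that separates $F$, shadow it by a stable minimal surface for a conformal metric on $M_j$, and show that $C_j$ has no way to cross.

\begin{proof}[Proof of Proposition~\ref{prop:connected}]
Suppose that $F$ is disconnected. Then there is a closed connected smooth surface $T\subset\E^3\sm F$, bounding a domain $W$, such that $F$ has points both inside and outside of $W$. Let $t$ be the signed distance from $T$, positive outside. Fix a thin tubular neighborhood $\cN=\{|t|<2\tau\}$ and $\delta>0$ such that $f\ge5\delta$ on $\cN$. We mostly drop the index $j$.

\emph{Step 1: A Euclidean weight for which $T$ is minimizing.}
Let $J$ be the area element of the parallel surfaces relative to $T$, so that $J^{-1}\nabla t$ is divergence free. Let $X=\chi(t)J^{-1}\nabla t$, where $0\le\chi\le1$ is supported in $(-\tau,\tau)$ and equals $1$ on $[-\frac\tau2,\frac\tau2]$. For small $\tau$, we can choose $\xi\in C_c^\infty(\cN)$ with $0\le\xi\le\sqrt{3/2}$ such that the weight $\omega:=(2-\xi^2)^4$ equals $(1+t^2)/J$ on $\{|t|\le\tau\}$. Then $\xi=\omega=1$ on $T$, and for unit vectors $\nu$,
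\begin{equation}\label{eq:defect}
\omega-X\cdot\nu\ge
\begin{cases}c\,(t^2+|\nu-\nabla t|^2)&\text{if }|t|\le\tau/2,\\ c&\text{otherwise.}\end{cases}
\end{equation}
For a bounded set $E'\subset\E^3$ of finite perimeter with outward normal $\nu$,
\[ \int_{\partial E'}\omega-|T|=\int_{\partial E'}(\omega-X\cdot\nu)+\int(1_{E'}-1_W)\dv X.\]
Suppose that $|E'\triangle W|\le\sigma$, with $\sigma$ small. By the relative isoperimetric inequality in $\{|t|>\tau/2\}$, the last integral is at most $C\sigma^{1/3}|\partial E'\cap\{|t|>\tau/2\}|$ in absolute value. So we can fix $0<\sigma<|W|/2$ such that
\begin{equation}\label{eq:calibration}
\int_{\partial E'}\omega\ge|T|+\frac12\int_{\partial E'}(\omega-X\cdot\nu)\quad\text{whenever }|E'\triangle W|\le\sigma.
\end{equation}
(Compare the $L^1$-local minimality theorem of Morgan and Ros~\cite{MR}.)

\emph{Step 2: Transplanting the weight.}
Let $q\in(\frac14,\frac12)$ be a regular value of $Q$, and let $w$ be the capacitary potential of the compact set $\{Q\ge q\}$. That is, $w$ equals $1$ on this set, is harmonic elsewhere, and tends to zero at infinity. Comparing with the function $\min\{1,(8Q-1)_+\}$ and using~\eqref{eq:Q}, we see that $\int|\nabla w|^2\le Cm\to0$. For $s>0$, transplant $(w-s)_+^4$ to $Y$, extend it by zero, and apply the Sobolev inequality for $BV$ functions. This gives
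\[ \|(w-s)_+\|_{L^6(G)}^4\le C\|(w-s)_+\|_{L^6(G)}^3\|\nabla w\|_{L^2}+CA.\]
Hence $w\to0$ in measure on $G$.

Let $\eta=\theta(1-w)$, where $\theta$ is a fixed smooth convex function with $\theta=0$ on $[0,\frac12]$ and $\theta(1)=1$. Then $\eta$ is smooth and subharmonic, $0\le\eta\le1$, and $\eta\to1$ in measure on $G$. On its support $|du|\le C$. Since $u$ is harmonic, the function $\hat\xi:=\xi\circ u$ has bounded gradient and bounded Laplacian there. Define
\[ \zeta=\eta\hat\xi,\qquad U=2-\zeta^2,\qquad\tilde g=U^4g.\]
Then $\frac12\le U\le2$ and $U^4\ge\omega\circ u$, and $U=2$ near $\partial M$ and near infinity. Since $\Delta\eta\ge0$,
\[ \zeta\Delta\zeta\ge2\eta\langle\nabla\zeta-\eta\nabla\hat\xi,\nabla\hat\xi\rangle-C\ge-\tfrac12|\nabla\zeta|^2-C.\]
So $-\Delta U\ge|\nabla\zeta|^2-C$, and
\begin{equation}\label{eq:scalar}
R_{\tilde g}=U^{-5}(R_gU-8\Delta U)\ge c|\nabla\zeta|^2-C.
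\end{equation}

\emph{Step 3: A stable surface.}
For $E\subset M$, write $E'=u(E\cap G)$. Minimize the $\tilde g$-area $\int_{\partial E}U^4$, including any part on $\partial M$, among sets $E$ that satisfy $|E'\triangle W|\le\sigma$ and lie inside a very large mean-convex sphere. Since $\eta\to1$ in measure on $G$, Fubini's theorem gives $s_j\to0$ such that the competitor $G\cap u^{-1}(\{t<s_j\})$ has $\tilde g$-area $|T|+o(1)$. So the minimizer $E$ satisfies, by~\eqref{eq:calibration},
\begin{align*}
|T|+\frac12\int_{\partial E'}(\omega-X\cdot\nu)&\le\int_{\partial E\cap G}\omega\circ u+o(1)\\
&\le\int_{\partial E}U^4+o(1)\le|T|+o(1).
\end{align*}
Together with~\eqref{eq:defect}, this has the following consequences:
\begin{equation}\label{eq:converge}
\begin{gathered}
t\to0\ \text{ and }\ \nu-\nabla t\to0\ \text{ in measure on }\partial E',\\
|\partial E\sm G|\to0,\qquad|\partial E|\to|T|,\qquad\zeta\to1\text{ in measure on }\partial E.
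\end{gathered}
\end{equation}
The perimeter of $E'$ outside any neighborhood of $T$ tends to zero. So $E'$ subconverges in $L^1(\E^3)$, and the limit is $W$ or $\emptyset$. The constraint excludes $\emptyset$. Thus $|E'\triangle W|\to0$, and the constraint is inactive for large $j$. By regularity theory and the maximum principle, $\partial E$ consists of components of $\partial M$ and of smooth closed stable $\tilde g$-minimal surfaces in the interior.

Since $M$ has no interior minimal surfaces, it is diffeomorphic to $\R^3$ with finitely many balls removed~\cite[Lemma 4.1]{HI}. So each interior component of $\partial E$ encloses a bounded region. The maximal such regions $V_1,V_2,\dots$ are disjoint and cover $E$. We have $\sum|V_i'|\ge|W|/2$, while $\sum|V_i'|^{2/3}\le C\sum|\partial V_i'|\le C$. Hence one of them, which we call $V$, has $|V'|\ge c$. Let $S$ be the component of $\partial E$ that encloses it. The argument used for $E'$ shows that
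\begin{equation}\label{eq:V}
|V'\triangle W|\to0.
\end{equation}
By lower semicontinuity of perimeter and~\eqref{eq:converge}, $|S|\to|T|$.

\emph{Step 4: The surface has no tentacles.}
We check that Proposition~\ref{prop:tentacle} applies to $(S,\tilde g)$. Lengths for $g$ and $\tilde g$ are comparable, and by~\eqref{eq:converge}, the two areas of any subset of $S$ differ by $o(1)$. Stability and the Gauss equation give
\[ \int_S|\nabla\phi|^2+\kappa\phi^2\ge\frac12\int_SR_{\tilde g}\phi^2\]
in the metric $\tilde g$. By~\eqref{eq:scalar}, this implies~\eqref{eq:spectral}. Taking $\phi=1$ and using Gauss-Bonnet, it also implies $\int_S|\nabla\zeta|^2\le C$. Since $|S\cap\{\zeta<\frac12\}|\to0$, the co-area formula and the Cauchy-Schwarz inequality provide a level $z\in(\frac14,\frac12)$ such that $S_0:=S\cap\{\zeta>z\}$ satisfies
\[ |\partial S_0|\to0\quad\text{and}\quad|S\sm S_0|\to0.\]
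On $S_0$ we have $u\in\cN$ and $|du|\le C$. Let $\Pi:S_0\to T$ be $u$ followed by the nearest point projection. Its differential is bounded, and its Jacobian tends to $1$ in measure by~\eqref{eq:converge}. So for $D\subset S$ we have $\Pi_\#\cur{D\cap S_0}=\beta\cur T$, where $\beta$ is an integer valued function with total variation at most $C|\partial D|+o(1)$ and $\int_T\beta=|D|+o(1)$, uniformly in $D$. If $k$ is an integer median of $\beta$, the Sobolev inequality on $T$ gives
\[ \big||D|-k|T|\big|\le\int_T|\beta-k|^2+o(1)\le C|\partial D|^2+o(1).\]
Since $0\le|D|\le|S|=|T|+o(1)$, this proves~\eqref{eq:isop}.

\emph{Step 5: Conclusion.}
Let $b=(4\delta-f_j\circ u^{-1})_+$ on $\overline Y$. It is bounded, has bounded gradient, and vanishes on $\cN\cap Y^*$ for large $j$. Since $|\cN\sm Y^*|\to0$ and $|\partial Y|\to0$, the divergence theorem gives
\[ \int_{\partial E'\cap Y}b\,X\cdot\nu=\int_{E'}\dv(bX)+o(1)\to0.\]
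As $X\cdot\nu\to1$ in measure on $\partial E'$, we conclude that $|S\cap\{f_j\le3\delta\}|\to0$. If $S$ had a point with $f_j\le\delta$, this set would contain a ball of radius $\delta/2$ in $(S,\tilde g)$, contrary to Proposition~\ref{prop:tentacle}. So for large $j$, the connected set $\{f_j<\delta\}$ misses $S$, and it lies entirely inside or entirely outside of $V$. But it contains $\psi_j(Y^*\cap B(y,\delta/2))$ for each $y\in F$. Each of these balls is disjoint from $T$, and there is one inside $W$ and one outside. This contradicts~\eqref{eq:V}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}\label{sec:converse}

We first approximate $d$ uniformly by a pseudometric $d'$ built from disjoint smooth simple closed curves $c_1,\dots,c_I$ in the interior of a fixed ball $B(r_0-1)$.

If $n=3$, we use Lemma~\ref{lem:curves}, and $d'$ pulls each $c_i$ to a point. If $n\ge4$, take a fine net in a ball supporting $d$, and join each pair $x,y$ in the net by a shortcut of length slightly greater than $d(x,y)$. After moving the endpoints slightly, we have distinct points $x_i,y_i$ and lengths $\ell_i>0$ such that the largest pseudometric $d'$ below the Euclidean distance with $d'(x_i,y_i)\le\ell_i$ is close to $d$. Choose $c_i$ to pass through $x_i$ and $y_i$.

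Fix a smooth positive superharmonic function $\varphi$ on $\E^n$ that is strictly superharmonic on $B(r_0-1)$ and equals $|x|^{2-n}$ for $|x|\ge r_0$. The metric $g_0=(1+\frac\mu2\varphi)^{4/(n-2)}g_\E$ has mass $\mu$ and nonnegative scalar curvature, which is positive near the curves. In the construction below, $r$ denotes the $g_0$-distance to $\bigcup c_i$. There is $r_2>0$ such that, for all small $\mu$, the tubes $\{r=\text{const}\le r_2\}$ are embedded and strictly mean-convex.

\underline{Claim:} Given the curves, $\eps>0$, and a bounded set, the following holds for small $\mu$ and suitable arbitrarily small $r_1$. We can change $g_0$ inside $\{r<r_1\}$ to a metric $g$ with $R_g\ge0$ and no closed minimal hypersurfaces, such that $\{r<r_1\}$ has volume at most $\eps$, and $|d_g-d'|\le C\eps$ on the part of the bounded set where $r>r_1$. Here $C$ depends only on the curves.

The theorem follows from the Claim. Indeed, a diagonal sequence has $m_j\to0$ and converging volumes. We apply Theorem~\ref{thm:limit} with $G_j=\{r>r_1\}$ and $u_j$ the identity, and the contraction that it produces is $d$.

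\begin{proof}[Proof of the Claim for $n=3$]
We use~\cite[Theorem 2.4]{KX}. Given a closed embedded curve in an oriented $3$-manifold, a constant $v_0\le0$, and $\eps'>0$, that theorem changes the metric in a tube of some radius $r_1<\eps'$ with the following effects. The scalar curvature drops by at most $\eps'$. The length of the curve is multiplied by $e^{v_0}$. Each boundary point of the tube is within distance $3r_1$ of the curve. The tube has volume at most $12\pi r_1^2$ times the original length of the curve. Finally, the level sets of $r$ in the tube are strictly mean-convex.

Apply this to each $c_i$, with $v_0$ very negative and $\eps'$ small. (We may use the largest of the radii as the common $r_1$.) Then $R_g\ge0$, and the boundary of each tube has small diameter. This gives $d_g\le d'+C\eps$. The reverse estimate follows by cutting out of a path the part between its first and last visits to each tube.

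If there were a closed minimal surface, there would be an outermost one, and each of its components would have area at most $16\pi\mu^2$ by the Penrose inequality~\cite{HI}. By the maximum principle, a component cannot lie in $\{r\le r_2\}$. So by the monotonicity formula, its area is bounded below by a positive constant depending only on the curves. For small $\mu$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of the Claim for $n\ge4$]
Fix one curve $c$, with data $x,y,\ell$ and $g_0$-arclength parameter $t$. Write $g_0=dr^2+h_r$ in Fermi coordinates, where $h_r$ is a metric on $c\times S^{n-2}$, and let $g_S$ be the round metric on $S^{n-2}$. We may assume $\eps<\ell/10$. Choose $\mu$, then $r_1$, and then $\rho$ small. We replace the tube by four pieces, listed from the outside in. Each has a parameter $s$ that increases inward.

\emph{The neck}, following Gromov and Lawson~\cite{GL}. The metric $ds^2+h_{r(s)}$ has scalar curvature
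\[ \dot r^2R_{g_0}+(1-\dot r^2)R_{h_r}-2\ddot rH_r,\]
where $H_r$ is the outward mean curvature of the tube. As $r\to0$, we have $r^2R_{h_r}\to(n-2)(n-3)$ and $rH_r\to n-2$. Let $r$ decrease from $r_1$ to $\rho$ with $1-\dot r^2=\chi(r)\sqrt{\rho/r}$, where $\chi$ is a cutoff that equals $1$ for $r\le r_1/2$ and $0$ near $r_1$. Where $\chi=1$ we have $2\ddot r=(1-\dot r^2)/2r$, so the scalar curvature is positive because $n-3>\frac12$. Elsewhere it is positive for small $\rho$ because $R_{g_0}>0$. At $r=\rho$ we have $\dot r=0$ and $\ddot r=1/4\rho$. Modify $r$ near this point so that it becomes constant, keeping $0\le\ddot r\le1/3\rho$, which preserves positivity. We rename the final radius $\rho$. The neck has length $O(r_1)$.

\emph{The transition.} Use $ds^2+(1-\theta)h_\rho+\theta\,(dt^2+\frac14\rho^2g_S)$, where $\theta(s)$ increases from $0$ to $1$ over an interval of length $C\rho$. After rescaling by $\rho^{-1}$, this converges smoothly as $\rho\to0$ to $ds^2+dt^2+(1-\frac34\theta)g_S$. So for a large dimensional constant $C$, the scalar curvature is positive and the volume forms of the slices decrease with $\theta$.

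\emph{The shaft.} Use $b(s,t)^2ds^2+dt^2+\frac14\rho^2g_S$ for $0\le s\le\ell/2$. Here $b\ge1$, and $b=1$ near $s=0$, near $s=\ell/2$, and near $t=x$ and $t=y$. On the set where $\eps\le s\le\frac\ell2-\eps$ and $\dist_c(t,\{x,y\})\ge\eps$, we take $b\ge(\ell+|c|)/\eps$.

\emph{The bottom.} Use $ds^2+a(s)^2dt^2+\frac14\rho^2g_S$ for $0\le s\le\eps$, where $a$ decreases from $1$ to $\eps$ and is constant near the endpoints. Then close up with the product of the circle and a rotationally symmetric convex cap of positive scalar curvature. This piece has diameter $O(\eps)$.

Since $a$ and $b$ do not depend on $\rho$, the last two pieces have positive scalar curvature for small $\rho$. The total volume is $O(r_1^{n-1})+O(\rho^{n-2})$. All slices are weakly mean-convex, and they are strictly so outside a compact interval of values of $s$. Multiply the slice metrics by $e^{-\eps'\chi_1(s)}$, where $\chi_1$ has compact support and has positive derivative on that interval. For small $\eps'$, all slices become strictly mean-convex and the scalar curvature stays positive.

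We estimate distances. Descending at $x$ and ascending at $y$ takes length $\ell+O(\eps)$. Since thin tubes can be avoided at negligible cost, $d_g\le d'+C\eps$. Conversely, consider a passage through the shaft that starts at the top at parameter $t$. If its length is at most $\ell+|c|$, then $s$ varies by at most $\eps$ on the set where $b$ is large. So $s$ must vary by at least $\frac\ell2-3\eps$ while the path is within $\eps$ of $x$ or $y$ in the $t$ coordinate. In all cases, the length of the passage is at least
\begin{equation}\label{eq:passage}
\tfrac\ell2+\dist_c(t,\{x,y\})-4\eps.
\end{equation}
The complement of the bottoms maps to $(\R^n,g_0)$ with lengths increased by a factor of at most $1+o(1)$: use the radius $r(s)$ on the necks, the radius $(1-\theta)\rho$ on the transitions, and the projection to $c$ on the shafts. Given a path, cut out the part between its first and last visits to each bottom. Apply~\eqref{eq:passage} to the at most $2I$ adjacent passages, and apply this map to the rest. We obtain $d'\le d_g+C\eps$.

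It remains to exclude closed minimal hypersurfaces. Let $w(r)=-\log\log\frac1r$. For small $r$, the trace of the $g_0$-Hessian of $w$ over any hyperplane is at least
\[ w''+\Big(\frac{n-3}r-C\Big)w'=w'\Big(\frac{n-4}r+\frac1{r\log(1/r)}-C\Big)>0.\]
So for a fixed cutoff $\chi_2$ and a fixed small $\eps_0>0$, the function $\Psi=|x|^2+\eps_0\chi_2(r)w(r)$ has the same positivity property on all of $\{r>0\}$, for all small $\mu$. Take $r_1$ so small that the values of $\Psi$ on $\{r=r_1\}$ are less than its minimum on $\{r\ge r_2\}$. If a compact stationary $(n-1)$-varifold met $\{r\ge r_2\}$, then on the part of its support in $\{r\ge r_1\}$, the function $\Psi$ would attain its maximum at a point with $r>r_1$. This contradicts the maximum principle~\cite{Whi}. So the support lies in the tubes of radius $r_2$. This is also impossible, since away from their core circles they are foliated by strictly mean-convex hypersurfaces.
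\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}\label{sec:volume}

The idea is to run a drawstring down a very long thin well. The well is nearly a cylinder, so we must take care not to create a minimal surface. Following the collar construction of Mantoulidis and Schoen~\cite{MS}, we use metrics $N^2dt^2+\gamma_t$ on $\R\times S^2$ for which the area form of $\gamma_t$ is independent of $t$. All slices are then minimal, and the scalar curvature is
\begin{equation}\label{eq:collar}
R=2\Big(\kappa_{\gamma_t}-\frac{\Delta_{\gamma_t}N}N\Big)-\frac{|\partial_t\gamma_t|^2}{4N^2}.
\end{equation}

\begin{lem}\label{lem:capsule}
For each integer $L\ge2$, there is a metric of this form on the product of a compact interval and $S^2$, with $R>0$, that agrees with the unit cylinder near both ends and has the following properties. Its diameter is at most $C$, its volume is at most $CL$, and it contains $L$ disjoint regions that are $C$-bilipschitz to a unit cube in their induced Riemannian metrics. The constant $C$ is independent of $L$.
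\end{lem}

\begin{proof}
We first work on the cap $D$ of area $\pi/2$ in the unit sphere $(S^2,g_S)$, which we identify conformally with the disk $\{|y|<1\}$. As in the drawstring metrics of~\cite{KX}, if $\gamma=e^{2(h-\phi)}g_S$ and $N=e^\phi$, then
\[ \kappa_\gamma-\Delta_\gamma N/N=e^{-2(h-\phi)}\big(1-\Delta h-|\nabla\phi|^2\big),\]
where the right side is computed with $g_S$. Since points have zero capacity, there is a radial $\phi\in C_c^\infty(D)$ with $-\log L=\phi(0)\le\phi\le0$ such that $\eps:=\int|\nabla\phi|^2$ is as small as we like. By rescaling, we can then make its support as small as we like. Fix a radial bump function $\beta\ge0$ in $D$ with integral $1$. Let $h\in C_c^\infty(D)$ be the radial solution of $-\Delta h=|\nabla\phi|^2-\eps\beta$, which satisfies $|h|\le\frac\eps{2\pi}\log\frac1{|y|}$. For $s\in[0,1]$, set
\[ \hat\gamma_s=e^{2(sh-e(s)\beta-s\phi)}g_S,\qquad\hat N_s=e^{s\phi},\]
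where the number $e(s)$ is determined by requiring the area to be $\pi/2$. If the support of $\phi$ is small enough, then $e(s)=O(\eps)$. It is smooth in $s$, and $e(0)=0$. The quantity $\kappa-\Delta\hat N_s/\hat N_s$ is a positive multiple of
\[ 1+(s-s^2)|\nabla\phi|^2-s\eps\beta+e(s)\Delta\beta,\]
which is positive for small $\eps$. After pulling back by radial diffeomorphisms that equal the identity near $\partial D$, we may assume that the area form of $\hat\gamma_s$ is independent of $s$.

Next consider the metrics $dz^2/p(z)+p(z)d\vartheta^2$ on $S^2$, where $z\in[-1,1]$. They have area form $dz\,d\vartheta$ and curvature $-p''/2$, and the round metric is given by $p_0=1-z^2$. For small $\sigma>0$, choose a smooth even function $p_\sigma$ with $p_\sigma(\pm1)=0$ and $\int_{-1}^1p_\sigma''=-4$, such that $-p_\sigma''\ge1$ everywhere and $-p_\sigma''=2/\sigma^2$ within distance $\sigma^2/4$ of the endpoints. Then $\frac12p_0\le p_\sigma\le2p_0$, and near the south pole the metric contains a copy of $(D,\sigma^2g_S)$.

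We now build the metric in stages. First, with $N=1$, move from $p_0$ to $p_\sigma$ through convex combinations. By~\eqref{eq:collar}, this can be done with $R>0$ over an interval whose length is independent of $\sigma$ and $L$. Second, over an interval of length $1$, replace the metric and lapse on the small cap by $(\sigma^2\hat\gamma_{s(t)},\hat N_{s(t)})$, where $s(t)$ goes from $0$ to $1$. On the cap, the first term of~\eqref{eq:collar} is at least $c(L)\sigma^{-2}$ and the second is independent of $\sigma$. So $R>0$ once $\sigma$ is small in terms of $L$. Third, keep the slice metric and lapse constant over an interval of length $L$. Finally, run the second and first stages backward.

For small $\sigma$, all slices have diameter at most $C$. The line through the south poles has length at most $C$, because $N=1/L$ along it in the third stage. This bounds the diameter. The volume bound holds because $N\le1$. The cubes are found in the part of the third stage where $|z|\le\frac12$.
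\end{proof}

Fix a metric $ds^2+\rho(s)^2g_S$ on $\R^3$ with $R\ge0$, which is Schwarzschild of mass $m_0>0$ for large $s$, such that $\rho'>0$ except on a compact interval where $\rho=1$. (Start with a convex cap and a piece of the unit cylinder, and continue by solving $2\rho\rho''=\theta(s)(1-\rho'^2)$, where $\theta$ increases from $0$ to $1$.) Insert the metric of Lemma~\ref{lem:capsule} into the cylindrical part. As in Section~\ref{sec:converse}, an arbitrarily small perturbation, supported where $R>0$, makes all slices strictly mean-convex. The result has no closed minimal surfaces.

Now multiply all lengths by $\lambda$. The mass becomes $\lambda m_0$, and the manifold is Schwarzschild outside a set of diameter $O(\lambda)$. We use isotropic coordinates there. As $\lambda\to0$, we have $\Omega(r)\GHto B(r)$ regardless of $L$, condition~\eqref{eq:boundary} holds, and
\[ \vol(\Omega(r))=\vol(B(r))+\lambda^3V_L+o(1),\]
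where $V_L$, the volume of the inserted piece, lies between $cL$ and $CL$. Let $L=j\to\infty$.

For (i), choose $\lambda_j$ so that $\lambda_j^3V_j=v$, and apply Corollary~\ref{cor:criterion}.

For (ii), choose $\lambda_j$ so that $m_0\lambda_j^4V_j=v$. There is a $C$-Lipschitz map $\Phi_j=(\Phi_j^0,\dots,\Phi_j^3)$ from $M_j$ to the sphere of radius $\lambda_j$ in $\E^4$ that has degree one on each of the $j$ cubes and is constant outside of them. By Stokes' theorem in $\E^4$,
\begin{equation}\label{eq:test}
\int_{\Omega_j(r)}\Phi_j^0\,d\Phi_j^1\wedge d\Phi_j^2\wedge d\Phi_j^3=\tfrac{\pi^2}2\,j\lambda_j^4\ge c>0.
\end{equation}
Suppose that a subsequence converges to an integral current space with current $T$. Then in suitable common metric spaces, $\cur{\Omega_j(r)}=T+R_j+\partial W_j$ with $\M(R_j)+\M(W_j)\to0$. Extend each $\Phi_j^a$ to the common space, keeping its Lipschitz constant and the bound $|\Phi_j^a|\le\lambda_j$. The left side of~\eqref{eq:test} is then at most
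\[ C\lambda_j\big(\M(T)+\M(R_j)\big)+C\,\M(W_j),\]
which tends to zero. This contradiction completes the proof.\qed

\end{document}
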